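\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Ok}{Ok}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}

\title{Pencils on threefolds of slope less than $26/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

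\begin{abstract}
Threefolds on the Noether line with large geometric genus are fibred in $(1,2)$-surfaces. We determine how far above the Noether line a structure of this kind persists. For every $s<\frac{26}5$, the threefolds of general type with $K^3\le sp_g$ and $p_g$ large have a pencil of surfaces of bounded volume, and this fails for $s=\frac{26}5$. More precisely, for each $k\ge1$ we find the optimal Noether inequality for threefolds of large genus with no pencil of surfaces of geometric genus at most $4k+1$. Its slope is $\frac{26k+2}{5k+3}$.

On the way we prove that this number is also the least slope of a family of surfaces of general type with $p_g\ge4k+2$ over a curve.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A \emph{pencil} on a smooth complex projective threefold $X$ is a dominant rational map to a curve with irreducible general fibre. Its \emph{member} $F$ is a general fibre on a smooth model where the map is a morphism. If $X$ is of general type then so is $F$. We write $\vol(X)$ and $\vol(F)$ for the canonical volumes, that is for $K^3$ and $K^2$ of the minimal models.

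Pencils govern the lower boundary of the geography of threefolds. The Noether inequality $\vol(X)\ge\frac43p_g(X)-\frac{10}3$ was proved in \cite{CCJ,CHJ}. Coughlan and Pignatelli \cite{CP} constructed threefolds attaining it as simple fibrations in $(1,2)$-surfaces, and conjectured that there are no others when $p_g$ is large. This was confirmed in \cite{CHPZ}, building on \cite{HZ2}. The model is Horikawa's description of the surfaces on the Noether line by pencils of genus two \cite{Ho}. For surfaces, Reid \cite{Re} conjectured that this is only the first step: pencils of bounded genus should exist up to slope $4$, with one inequality for each genus. For threefolds, the structure theorems that we know of all concern slope at most $2$.

In this paper we prove the three dimensional counterpart of Reid's conjecture, with the optimal limiting slope. Set
\[
s_k=\frac{26k+2}{5k+3},\qquad\text{so that}\qquad s_1=\tfrac72,\quad s_2=\tfrac{54}{13},\quad s_3=\tfrac{40}9,\quad s_k\nearrow\tfrac{26}5 .
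\]
We call a surface of general type \emph{$k$-extremal} if it has $p_g=4k+2$, volume $8k$, and its canonical image is the rational normal scroll of type $(3k+1,k-1)$. For $k\ge2$ these are the surfaces in the additional component of the moduli space that Horikawa found when $8$ divides $K^2$.

\begin{teo}\label{thm!main}
For every integer $k\ge1$ there is an integer $p_k$ with the following properties. Let $X$ be a threefold of general type with $p_g(X)\ge p_k$.
\begin{enumerate}
\item Either $X$ has a pencil with $p_g(F)\le4k+1$ and $\vol(F)\le s_kp_g(F)$, or
\begin{equation}\label{eq!line}
\vol(X)\ge s_k\bigl(p_g(X)+4k+2\bigr)-48k .
\end{equation}
\item If $X$ has no such pencil and equality holds in \eqref{eq!line}, then $X$ has a pencil of $k$-extremal surfaces over $\PP^1$.
\item Equality holds in \eqref{eq!line} for threefolds of arbitrarily large geometric genus all of whose pencils have $p_g(F)\ge4k+2$.
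\end{enumerate}
\end{teo}

For instance, a threefold of large genus with no pencil of surfaces with $p_g\le5$ satisfies the sharp inequality $\vol\ge\frac72p_g-27$. As $k$ grows we get a pencil of bounded volume below every slope $s<\frac{26}5$ (Theorem \ref{thm!pencil}). There is no such statement for $s=\frac{26}5$ (Corollary \ref{cor!sharp}).

The numbers $s_k$ come from a slope inequality for families of surfaces, analogous to the inequality of Cornalba--Harris \cite{CoH} and Xiao \cite{Xi} for families of curves.

\begin{teo}\label{thm!slope}
Let $f\colon X\to B$ be a relatively minimal fibration from a projective threefold with terminal singularities to a smooth curve. Suppose that the general fibre $F$ is of general type with $p_g(F)\ge4k+2$, for an integer $k\ge1$. Then
\[
K_{X/B}^3\ge\frac{26k+2}{5k+3}\,\deg f_*\omega_{X/B}.
\]
The constant is optimal for every $k$. If equality holds and the degree is positive, then $F$ is $k$-extremal and $f_*\omega_{X/B}$ is ample.
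\end{teo}

The earlier general bounds are $4(p_g(F)-2)/p_g(F)$, due to Ohno \cite{Oh}, and $4K_F^2/(K_F^2+4)$, due to Hu and Zhang \cite{HZ1}. Both are less than $4$. Barja \cite{Ba} has larger constants under additional assumptions on $F$. The constant $3K_F^2/p_g(F)$ conjectured by Barja and Stoppino \cite{BS} was disproved in \cite{HZ1}. The counterexamples in \cite[\S2.4]{HZ1} have slope exactly $s_k$, and Hu and Zhang deduced from them that no general bound can exceed $\frac{26}5$. Thus the examples are theirs, and what we prove is that they cannot be improved.

We encode the Harder--Narasimhan filtrations of Xiao's method in a convex body, following Boucksom and Chen \cite{BC}. The volume becomes the integral of a concave function, and the degree is at most a sum of its values at lattice points. Concavity and Clifford's theorem alone do not get past slope $4$. The gain comes from weak positivity for pairs, which forces the body to contain a specific truncated cone. The use of a divisor as a boundary to improve the positivity of direct images goes back to Esnault and Viehweg \cite{EV}.

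We do not compute $p_k$. Nor do we find the exact least slope for each value of $p_g(F)$ that is not congruent to $2$ modulo $4$.

Section \ref{sec!examples} describes the extremal threefolds and proves all the optimality statements. Section \ref{sec!convex} contains the inequality for concave functions, and Section \ref{sec!slope} derives Theorem \ref{thm!slope} from it. In Section \ref{sec!pencil} we produce a pencil of bounded volume. The main case there is that of threefolds fibred in curves over a surface, where the number $\frac{26}5$ appears a second time. Section \ref{sec!proof} concludes the proof of Theorem \ref{thm!main}.

\section{The extremal threefolds}\label{sec!examples}

In this section we recall the construction of \cite[\S2.4]{HZ1}, which follows Kobayashi \cite{Ko}, and we bound the pencils on the resulting threefolds.

Choose integers $v\ge u\ge2$. Let $Y=\PP^1\times\PP^1$ and $N=\oo_Y(u,v)$. The bundle $\PP(\oo_Y\oplus N^{2})$ has disjoint sections $\Sigma_0$ and $\Sigma_\infty\sim\Sigma_0+2N$. Let $X(u,v)$ be its double cover branched along $\Sigma_0$ and a general member of $|5\Sigma_\infty|$. This is a smooth threefold, fibred over $Y$ in curves of genus two. Its canonical class is the pull-back of the nef class $\Sigma_\infty+N+K_Y$, and the direct image of its canonical sheaf on $Y$ is
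\begin{equation}\label{eq!split}
\oo_Y(3u-2,3v-2)\oplus\oo_Y(u-2,v-2).
\end{equation}
Therefore
\[
p_g=(10u-4)v-(4u-2),\qquad K^3=(52u-48)v-48(u-1).
\]

\begin{prop}\label{prop!examples}
Let $u=k+1$ and $X=X(u,v)$.
\begin{enumerate}
\item Equality holds in \eqref{eq!line}.
\item The second projection $f\colon X\to\PP^1$ has $k$-extremal general fibre, and $K_{X/\PP^1}^3=s_k\deg f_*\omega_{X/\PP^1}>0$.
\item Every pencil on $X$ has $p_g(F)\ge4k+2$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) holds because $s_k=(52u-48)/(10u-4)$. The general fibre of $f$ has $K^2=8(u-1)$, and it is $k$-extremal by \eqref{eq!split}. Moreover $K_{X/\PP^1}^3=(52u-48)v$ and $f_*\omega_{X/\PP^1}=\oo(3v)^{3u-1}\oplus\oo(v)^{u-1}$. This proves (2).

For any pencil, $p_g(F)$ is at least the dimension of the restriction of $H^0(K_X)$ to $F$. If $F$ dominates $Y$, this dimension is at least $(3u-1)(3v-1)$. Otherwise $F$ is the preimage of a moving curve in $Y$. This curve dominates one of the two factors, so the two summands of \eqref{eq!split} give at least $3u-1$ and $u-1$ independent sections on $F$.
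\end{proof}

\begin{cor}\label{cor!sharp}
The threefolds $X(u,u)$ satisfy $K^3<\frac{26}5p_g$, and every pencil on them has $\vol(F)\ge8u-8$.
\end{cor}

\begin{proof}
Use the formulas above, Proposition \ref{prop!examples}(3) and Noether's inequality for $F$.
\end{proof}

\begin{remark}
For $u=1$ the construction gives a blowup of the simple fibration $X(2v;3v)$ of Coughlan and Pignatelli, see \cite[Proposition 5.1]{CP}. So a single series of threefolds lies on the Noether line and on all the lines \eqref{eq!line}.
\end{remark}

\section{Concave functions and lattice points}\label{sec!convex}

This section is elementary. We call a subset of $\RR^n_{\ge0}$ or of $\NN^n$ a \emph{lower set} if it is stable under decreasing the coordinates.

\subsection{Weighted diagrams}
A \emph{weighted diagram} is a triple $(P,A,w)$ as follows. The first entry is a compact convex lower set $P\subset\RR^3_{\ge0}$, with coordinates $x,y,t$. It is the region under the graph of a concave function $G$ on $\Delta=P\cap\{t=0\}$, and $G$ is nonincreasing in each variable. The second is a lower set $A\subset\NN^2$ contained in $\Delta$. The third is a function $w$ on $A$, nonincreasing in each variable, with $0\le w\le G$.

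We write the rows of $A$ as $\{0,\dots,a_y\}\times\{y\}$ for $0\le y\le h$, and we set
\[
p=\#A,\qquad I=12\int_\Delta G,\qquad S=\sum_Aw .
\]
Let $\hat w$ be the least concave function on $[0,a_0]$ with $\hat w(x)\ge w(x,0)$ at the integers.

\begin{df}\label{def!admissible}
The diagram is \emph{admissible} if one of the following holds.
\begin{enumerate}
\item[(A)] The set $A$ contains $(2,0)$ and $(0,2)$.
\item[(B)] After possibly exchanging $x$ and $y$, we have $h=1$ and $w(x,0)\le G(0,1)$ for $a_1<x\le a_0$.
\item[(C)] We have $h\le1$, and $\bigl(\frac{x-2}3,1,\frac{\hat w(x)}3\bigr)\in P$ for all real $x$ with $2\le x\le a_0-2$.
\end{enumerate}
\end{df}

\begin{prop}\label{prop!convex}
Let $(P,A,w)$ be admissible, with $G>0$ on $\Delta$ and $p\ge4k+2$ for an integer $k\ge1$. Then $I\ge s_kS$. If equality holds then $h=1$, $(a_0,a_1)=(3k+1,k-1)$, $\Delta=\conv A$, and $w=G$ on $A$.
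\end{prop}

The proof occupies the rest of the section. The mean of a function over an interval of length zero is understood to be its value.

\begin{lem}\label{lem!means}
Let $\psi\ge0$ be concave and nonincreasing on $[0,a]$, with mean $m$.
\begin{enumerate}
\item For $0\le\beta<a$, the mean of $\psi$ over $[0,\beta]$ lies between $m$ and $(2-\beta/a)m$. In particular $m\le\psi(0)\le2m$.
\item If $a$ is an integer, then $M:=\frac1{a+1}\sum_{x=0}^a\psi(x)\le m$.
\item For integers $0\le b<a$ we have $\sum_{x=b+1}^a\psi(x)\ge(a-b)(a-b-1)M/a$. If $a>2b+1$, then also $\sum_{x=b+1}^{a-b-1}\psi(x)\ge(a-2b-1)M$.
\end{enumerate}
\end{lem}

\begin{proof}
The graph of $\psi$ lies below the line through $(\beta,\psi(\beta))$ and $(a,0)$ to the left of $\beta$, and above it to the right. So the share of the integral, or of the sum, coming from the right of $\beta$ is at least what it is for the function $a-x$. This gives the upper bound in (1) and the first part of (3). The lower bound in (1) is clear.

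For (2), concavity gives $\sum\psi(x)\le am+\frac12(\psi(0)+\psi(a))\le(a+1)m$. The last claim holds because $\psi(x)+\psi(a-x)$ does not decrease as $x$ approaches $a/2$.
\end{proof}

Suppose that $\Delta$ contains $[0,a]\times\{y\}$ and $[0,b]\times\{y+1\}$, and that $G$ has means at least $m$ and $m'$ on these segments. Apply concavity between the points $(\theta a,y)$ and $(\theta b,y+1)$, for $0\le\theta\le1$. On the trapezium $T$ spanned by the two segments we get
\begin{equation}\label{eq!strip}
12\int_TG\ge(4a+2b)m+(2a+4b)m'.
\end{equation}
Let $m_y$ be the mean of $G(\cdot,y)$ over $[0,a_y]$. By \eqref{eq!strip} and Lemma \ref{lem!means}(2), for every $s>0$
\begin{equation}\label{eq!rows}
\begin{gathered}
I-sS\ge\sum_{y=0}^hC_ym_y,\\
C_y=(4a_y+2a_{y+1})+(2a_{y-1}+4a_y)-s(a_y+1).
\end{gathered}
\end{equation}
Here the first bracket is omitted for $y=h$ and the second for $y=0$.

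\subsection{Case (A)}
We show that $I>sS$ for $s=s_k$. We may replace $A$ by $\ZZ^2\cap\conv A$ and $w$ by $G$, and we may assume $h\le a_0$ by symmetry. Then $a_y\ge h-y$. Since $s<\frac{26}5$, for $0<y<h$ we get $C_y\ge4+8a_y-s(a_y+1)>0$.

Suppose first that $h=2$. By concavity, the mean of $G(\cdot,1)$ over $[0,\frac12(a_0+a_2)]$ is at least $\frac12(m_0+m_2)$. This interval has length at least $a_1/2$, so $m_1\ge\frac13(m_0+m_2)$ by Lemma \ref{lem!means}(1). It is then enough to check that the numbers
\begin{align*}
3C_0+C_1&=14a_0+14a_1+2a_2-s(3a_0+a_1+4),\\
3C_2+C_1&=2a_0+14a_1+14a_2-s(a_1+3a_2+4)
\end{align*}
are positive. Convexity gives $a_0+a_2\le2a_1+1$, hence $p\le3a_1+4$.
\begin{itemize}
\item If $a_1\ge4$, then $s<\frac{26}5$ shows that they exceed $\frac{28}5(a_1-4)$ and $\frac15(46a_1-104)$ respectively.
\item If $a_1\in\{2,3\}$, then $k\le2$ and $s<\frac{14}3$, so both exceed $\frac{28}3(a_1-2)$.
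\item If $a_1=1$, then $s=\frac72$ and both are at least $2a_0-\frac72>0$.
\end{itemize}

Now let $h\ge3$. Since $(0,3)\in\Delta$, the mean of $G(\cdot,1)$ over $[0,\frac23a_0]$ is at least $\frac23m_0$. By Lemma \ref{lem!means}(1) and monotonicity,
\[
m_1\ge\tfrac12m_0,\qquad m_{h-1}\ge\tfrac12m_h,\qquad m_h\le2m_0 .
\]
So it is enough to check that $U>0$ and $U+2V>0$, where
\begin{align*}
U&=C_0+\tfrac12C_1=5a_0+6a_1+a_2-s\bigl(a_0+\tfrac12a_1+\tfrac32\bigr),\\
V&=C_h+\tfrac12C_{h-1}=a_{h-2}+6a_{h-1}+5a_h-s\bigl(a_h+\tfrac12a_{h-1}+\tfrac32\bigr).
\end{align*}
We have $3\le a_0\le\frac32a_1+1$, $h\le a_1+1$ and $p\le a_0+1+h(a_1+1)$.
\begin{itemize}
\item If $a_1\ge4$, then $s<\frac{26}5$ gives $U>\frac{31}{10}a_1-7\ge\frac{27}5$ and $V>-\frac{13}5$.
\item If $a_1=3$, then $p\le22$ and $s<5$, so $U>4$ and $V>-2$.
\item If $a_1=2$, then $p\le14$ and $s<\frac92$, so $U>\frac{13}4$ and $V>-1$.
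\end{itemize}
This settles case (A).

\subsection{Case (B)}
We begin with a computation valid for every diagram with $h=1$. Write $a=a_0$ and $b=a_1$, so that $p=a+b+2$, and set
\[
\sigma=\frac{26p-44}{5p+2},\qquad\lambda=\frac{\sigma-2}8=\frac{2(p-3)}{5p+2}.
\]
The number $\sigma$ increases with $p$ and equals $s_k$ for $p=4k+2$, so $s_k\le\sigma<\frac{26}5$. For $s=\sigma$ the coefficients in \eqref{eq!rows} factor as
\begin{equation}\label{eq!factor}
C_0=-\lambda(3a-5b-4),\qquad C_1=\lambda(5a-3b+4)>0 .
\end{equation}
If $3a\le5b+4$ we get $I>\sigma S$ at once. So whenever $h=1$ we may assume $3a>5b+4$. As $p\ge6$, this implies $a\ge4$.

Now assume (B), and keep $s=\sigma$. Put $u=G(0,1)$, so that $u/2\le m_1\le u$. Put
\[
M=\frac1{a+1}\sum_{x=0}^aG(x,0),\qquad J=\sum_{x=b+1}^a\bigl(G(x,0)-u\bigr)_+ .
\]
Condition (B) gives $S\le(a+1)M+(b+1)m_1-J$.

Suppose that $a\le3b+4$. Let $d=a-b$ and $u_0=(d-1)M/a$. By Lemma \ref{lem!means}(3), $J\ge d(u_0-u)_+$. Since $2b+4<3d$, we have $C_1<8\lambda d<\sigma d$. Then \eqref{eq!strip} gives
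\begin{align*}
I-\sigma S&\ge C_0M+\tfrac12C_1u+\sigma d(u_0-u)_+\ge C_0M+\tfrac12C_1u_0\\
&=\frac{\lambda M}{2a}\bigl((3b-a)(a+b)+7a-b-4\bigr)\\
&\ge\frac{\lambda M}{2a}(3a-5b-4)>0 .
\end{align*}

Suppose that $a\ge3b+5$. Cut the trapezium along the segment from $(0,1)$ to $(a,0)$, and apply \eqref{eq!strip} to the two triangles; its proof applies to any two horizontal segments at distance one. We get $I\ge4aM+2au+4bm_1$. Note that $4b\le\sigma(b+1)$, because $\sigma\ge\frac72$ always and $\sigma>4$ when $b>7$. Using $m_1\le u$ and Lemma \ref{lem!means}(3),
\[
I-\sigma S\ge(C_0-2b)M+C_1u+\sigma(a-2b-1)(M-u)_+ .
\]
As a function of $u\ge0$, the right hand side is least at $u=0$ or at $u=M$. The first value is $(4a-2\sigma(b+1))M>0$. The second is $(\lambda(2p+4)-2b)M$, which is positive since $\lambda(2p+4)>\frac45(a+b-1)$. This settles case (B), with strict inequality.

\subsection{Case (C)}
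Again write $a=a_0\ge4$, and $b=a_1$ if $h=1$. From now on $m_0$ denotes the mean of $\hat w$. Inequality \eqref{eq!rows} remains valid, because $w(\cdot,0)\le\hat w\le G(\cdot,0)$. We may assume $m_0>0$, since otherwise $S=0<I$.

Put $\beta=(a-4)/3$ and let $m^*$ be the mean of $G(\cdot,1)$ over $[0,\beta]$. By concavity, the mean of $\hat w$ over $[2,a-2]$ is at least $m_0$. So (C) gives
\[
m^*\ge m_0/3 .
\]

Suppose first that $h=1$ and $b>\beta$, and put $\delta=3b+4-a\ge1$. By Lemma \ref{lem!means}(1), $m_1\ge bm_0/(3b+\delta)$. It is enough to find $s\ge s_k$ for which $C_1$ and $(3b+\delta)C_0+bC_1$ are positive. If $\delta\ge3$ take $s=\sigma$; by \eqref{eq!factor} the second number is $\lambda\delta(3\delta-8)>0$. If $\delta\in\{1,2\}$ then $p=4b+6-\delta$, so $k\le b$ and we take $s=s_b$. Then $C_1>0$, and the second number is
\[
52b^2+56b+16\delta-4\delta^2-s_b(10b^2+16b+5\delta-\delta^2).
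\]
This is at least $8$, because $s_b(10b^2+16b+6)=52b^2+56b+4$.

Suppose finally that $h=0$, or that $h=1$ and $b\le\beta$. By \eqref{eq!strip} and Lemma \ref{lem!means},
\[
I\ge(14\beta+16)m_0+(10\beta+8)m^*,\qquad S\le(3\beta+5)m_0+nm^* .
\]
Here $n=0$ if $h=0$, and $n=\beta+1$ if $b=\beta$. If $\alpha:=\beta-b>0$, then
\[
n=(b+1)(2-b/\beta)=\beta+1+\alpha(1-\alpha)/\beta .
\]
Since $\alpha,\beta\in\frac13\ZZ$, in all cases $10\beta+8>\frac{26}5n$. Hence
\begin{equation}\label{eq!last}
I-s_kS\ge\frac{m_0}3\bigl(52\beta+56-s_k(9\beta+15+n)\bigr).
\end{equation}

If $n>\beta+1$, then $\alpha\in\{\frac13,\frac23\}$ and $n=\beta+1+\frac2{9\beta}$. In this case $p\le4b+8$, so $s_k\le s_{b+1}=\frac{52b+56}{10b+16}$. The bracket in \eqref{eq!last}, multiplied by $10b+16$, is at least
\[
272\alpha-\frac{2(52b+56)}{9\beta}\ge\frac{272}3-\frac{112}3>0 .
\]

If $n\le\beta+1$, we use $p\le4\beta+6$, which gives $s_k\le\frac{52\beta+56}{10\beta+16}$. So the bracket is nonnegative, and it vanishes only if $h=1$ and $b=\beta=k-1$. If moreover $I=s_kS$, then every estimate above is an equality. Since $G>0$, this forces $\Delta=\conv A$. It also forces $w=\hat w=G$ on the first row and $w=G$ on the second. Proposition \ref{prop!convex} is proved. \qed

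\section{The slope of a fibration in surfaces}\label{sec!slope}

In this section we attach an admissible weighted diagram to a fibration. We use the following form of weak positivity \cite[Theorem 1.1]{Fu}.

\begin{teo}\label{thm!WP}
Let $(V,\Theta)$ be a projective log canonical pair and $\varphi\colon V\to B$ a surjective morphism to a smooth curve. If $m(K_V+\Theta)$ is Cartier, $m>0$, then $\varphi_*\oo_V(m(K_{V/B}+\Theta))$ is nef.
\end{teo}

\subsection{The diagram of a fibration}\label{sec!diagram}
Let $f\colon X\to B$ be a fibration from a smooth projective threefold to a curve, with fibres of general type. Put $\E_m=f_*\omega_{X/B}^m$ and $\E=\E_1$. These bundles are nef, so $\deg\E_m\sim\vol(K_{X/B})m^3/6$.

On a relatively minimal model $K_{X/B}$ is nef \cite[Theorem 1.4]{Oh}, and its cube is $\vol(K_{X/B})$. Hence we may study Theorem \ref{thm!slope} on any smooth model.

Let $F$ be a very general fibre, $p=p_g(F)$ and $R_m=H^0(F,mK_F)$. Let $\E_m^t$ be the largest term of the Harder--Narasimhan filtration of $\E_m$ whose slopes are all at least $t$, and let $R_m^t\subset R_m$ be its fibre. Then $R_m^0=R_m$ and $R_m^tR_n^{t'}\subset R_{m+n}^{t+t'}$, and $R^t_m=0$ once $t/m$ is large. The \emph{weight} of a nonzero $\phi\in R_m$ is the largest $t$ with $\phi\in R_m^t$. Let $\mu_1\ge\dots\ge\mu_p\ge0$ be the jumps of $R_1^t$, with multiplicities. Their sum is $\deg\E$.

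If $p\ge1$, then $K_{X/B}-\mu_1F$ is pseudoeffective. Intersecting with $K_{X/B}^2$ on a relatively minimal model gives the standard bound
\begin{equation}\label{eq!easy}
\vol(K_{X/B})\ge\mu_1\vol(F)\ge\frac{\vol(F)}p\deg\E .
\end{equation}

Assume from now on that $p\ge6$, and choose a subbundle $\E'\subset\E_1^{\mu_2}$ of rank two. After blowing up $X$, we may suppose that the images of $f^*\E'$ and of the nonzero $f^*\E_1^t$ in $\omega_{X/B}$ are invertible. We may also suppose that the union of the corresponding fixed divisors has simple normal crossings.

The fibre of $\E'$ defines a morphism $F\to\PP^1$. Let $g\colon F\to Y$ be its Stein factorization, $C$ a very general fibre of $g$, $\gamma\ge2$ the genus of $C$, and $q$ a point of $C$. A section $\phi\in R_m$ vanishing to order exactly $x$ along $C$ has a \emph{leading coefficient} in $H^0(C,mK_C)$. Let $\nu(\phi)=(x,j)$, where $j$ is the order of the leading coefficient at $q$. We extend $\nu$ to effective $\QQ$-divisors, and write $\Ok(L)$ for the Okounkov body of a big divisor $L$ on $F$ \cite{LM}.

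Let $\K\subset\RR^3$ be the closure of the set of points
\[
\tfrac1m\bigl(\nu(\phi),t\bigr),\qquad m\ge1,\quad t\ge0,\quad 0\ne\phi\in R_m^t .
\]
This is a convex body, and its volume is $\lim\deg\E_m/m^3=\vol(K_{X/B})/6$ by \cite[\S1]{BC}. Its base $\Ok(K_F)$ has area $\vol(F)/2$. Define $P$ as the set of points $(x,y,t)$ with $y\ge0$ such that the fibre of $\K$ over $(x,t)$ is a nonempty segment of length at least $2y$. Then $P$ is compact and convex. In the notation of Section \ref{sec!convex},
\begin{equation}\label{eq!volumes}
I=\vol(K_{X/B}),\qquad 4\area\Delta=\vol(F).
\end{equation}

For a subspace $V\subset R_m$, let $W_x(V)\subset H^0(C,mK_C)$ consist of zero and of the leading coefficients of the elements of order $x$. For $V=R_m^t$ and $x\ge1$ we have
\begin{equation}\label{eq!nested}
W_x(V)\subset W_{x-1}(V).
\end{equation}
Indeed, let $z$ be a local coordinate on $Y$. Since $C$ is very general, an element of order $x$ moves in a family $(z-\zeta)^x\psi_\zeta\in V$ as the fibre $z=\zeta$ moves. Its derivative with respect to $\zeta$ has order $x-1$ and the same leading coefficient, up to the factor $-x$. It follows from \eqref{eq!nested} that $P$ is a lower set.

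\begin{lem}\label{lem!length}
Suppose that a nonzero subspace of $W_x(R_m^t)$ has moving part of degree $e$. Then the fibre of $\K$ over $\frac1m(x,t)$ is nonempty, of length at least $e/m$.
\end{lem}

\begin{proof}
We may assume $e>0$. Since $K_F$ is big, for some $m_0$ the space $W_0(R_{m_0})$ contains, up to fixed points, a complete linear series $|D|$ on $C$ of degree at least $e+2\gamma$. Let $M$ be the moving part in the statement. By the base point free pencil trick, $W_{nx}(R_{nm+m_0}^{nt})$ contains $H^0(D+nM)$ up to fixed points. So at least $ne$ different orders at $q$ occur in it. Divide by $nm+m_0$ and let $n\to\infty$.
\end{proof}

We now define
\begin{gather*}
A=\{(x,y)\in\NN^2\mid\dim W_x(R_1)>y\},\\
w(x,y)=\max\{t\mid\dim W_x(R_1^t)>y\}.
\end{gather*}
By \eqref{eq!nested}, $A$ is a lower set and $w$ is nonincreasing. Since $\dim R_1^t=\sum_x\dim W_x(R_1^t)$, the values of $w$ are $\mu_1,\dots,\mu_p$. Hence
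\begin{equation}\label{eq!degree}
\#A=p,\qquad S=\deg\E .
\end{equation}
By Clifford's theorem, a subspace of $H^0(K_C)$ of dimension $y+1$ has moving part of degree at least $2y$. So $(x,y,w(x,y))\in P$ by Lemma \ref{lem!length}, and $(P,A,w)$ is a weighted diagram.

\subsection{Two consequences of weak positivity}
The first lemma produces points of $\K$ that do not come from products of canonical forms.

\begin{lem}\label{lem!extension}
Let $\phi_j\in R_1$ be finitely many nonzero sections of weights $t_j$, and let $c_j$ be nonnegative rational numbers. Put
\[
D=\sum c_j\dv\phi_j,\qquad c=\sum c_j,\qquad t=\sum c_jt_j .
\]
Let $\Theta$ be a $\QQ$-divisor with $0\le\Theta\le D$ and with coefficients at most $1$. Then
\[
\bigl(\Ok(K_F+\Theta)+\nu(D-\Theta)\bigr)\times\{t\}\subset(1+c)\K .
\]
\end{lem}

\begin{proof}
Write $K_{X/B}=M_j+Z_j$, where $\oo_X(M_j)$ is the image of $f^*\E_1^{t_j}$. For rational $\epsilon>0$, the divisor $M_j-(t_j-\epsilon)F$ is the pull-back of an ample $\QQ$-divisor on $\PP(\E_1^{t_j})$. Put $M=\sum c_jM_j$ and $Z=\sum c_jZ_j$. Let $\Xi$ be obtained from $Z$ by lowering to $1$ all the coefficients larger than $1$.

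Since $M-(t-c\epsilon)F$ is semiample, it is $\QQ$-linearly equivalent to an effective $H$ with $(X,\Xi+H)$ log canonical. By Theorem \ref{thm!WP}, for $m$ sufficiently divisible, all the slopes of $f_*\oo_X(m(K_{X/B}+\Xi+M))$ are at least $m(t-c\epsilon)$. So the inclusion of this bundle in $\E_{m(1+c)}$, given by the effective divisor $m(Z-\Xi)$, factors through $\E_{m(1+c)}^{m(t-c\epsilon)}$. Only countably many bundles arise in this way. Their fibres at the very general point $f(F)$ are therefore the full spaces of sections on $F$.

Now $D=Z|_F+M'$, with $M'$ effective and $M'\sim_\QQ M|_F$. Comparing coefficients, $\Theta\le\Xi|_F+M'$. Hence the divisor $m(D-\Theta)$ gives an inclusion
\[
H^0\bigl(F,m(K_F+\Theta)\bigr)\subset R_{m(1+c)}^{m(t-c\epsilon)} .
\]
Apply $\nu$ and let $\epsilon\to0$.
\end{proof}

\begin{cor}\label{cor!positive}
For every $N$ there is $\epsilon>0$ such that $G\ge\epsilon\mu_1$ on $\Delta$ whenever $\vol(F)\le N$.
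\end{cor}

\begin{proof}
Let $\pi\colon F\to F_0$ be the minimal model. The pairs $(F_0,D_0)$ with $K_{F_0}^2\le N$ and $D_0\in|K_{F_0}|$ form a bounded family. So there is a rational $c>0$, depending only on $N$, such that every $(F_0,cD_0)$ is log canonical.

Take $\phi\in R_1$ of weight $\mu_1$. Let $D=c\dv\phi$, and obtain $\Theta$ by lowering to $1$ the coefficients of $D$ that are larger than $1$. By log canonicity, $K_F+\Theta\ge\pi^*(K_{F_0}+\pi_*D)$. So the inclusion of $H^0(m(K_F+\Theta))$ in $R_{m(1+c)}$ is bijective. Lemma \ref{lem!extension} now gives the claim with $\epsilon=c/(1+c)$.
\end{proof}

For $Q\in Y$ let $C_Q$ be the reduced fibre of $g$ over $Q$, and put
\[
K_g=K_{F/Y}-\sum_Q(g^*Q-C_Q).
\]

\begin{lem}\label{lem!vertical}
Let $\Theta_h$ be an effective $\QQ$-divisor on $F$, all of whose components dominate $Y$, with $\Theta_hC=1$. Then $K_g+\Theta_h$ is numerically the sum of a nef divisor and an effective divisor supported on fibres of $g$.
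\end{lem}

\begin{proof}
Choose a finite cover $Y'\to Y$ such that the normalization $F'$ of $F\times_YY'$ has reduced fibres over $Y'$. Then $K_{F'/Y'}$ is the pull-back of $K_g$. Indeed, along a component of multiplicity $a$ over a point of ramification index $n$, with $a\mid n$, the divisor $K_{F'/Y'}$ is smaller than the pull-back of $K_{F/Y}$ by the coefficient $(n-1)-(\frac na-1)=\frac na(a-1)$.

The pull-back of $\Theta_h$ has coefficients at most $1$. Let $\Theta''$ be its strict transform on a log resolution $F''$. By Theorem \ref{thm!WP}, for $m$ sufficiently divisible the direct image of $m(K_{F''/Y'}+\Theta'')$ is nef. Its evaluation map is surjective along the general fibre. After further blowups in special fibres, the image of this map is a nef line bundle, which differs from $m(K_{F''/Y'}+\Theta'')$ by an effective vertical divisor. Push this decomposition forward to $F$.
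\end{proof}

\begin{prop}\label{prop!admissible}
The diagram $(P,A,w)$ is admissible.
\end{prop}

\begin{proof}
Some nonzero element of the fibre of $\E'$ vanishes on $C$, so $a_0\ge1$ and $w(1,0)\ge\mu_2$. If $a_0=1$, then $A$ has two columns, and $w(0,y)\le\mu_2\le G(1,0)$ for $y\ge1$. So (B) holds with the coordinates exchanged. If $a_0\ge2$ and $h\ge2$, then (A) holds. We may therefore assume $h\le1$. Write $a=a_0$.

\emph{Step 1.} For $0\le i\le a$ choose $\phi_i\in R_1$ of order $i$ along $C$ and of weight $w(i,0)$. Suppose that $Y=\PP^1$. We claim that either (B) holds, or all the $\phi_i$ are sections of one summand $L\cong\oo(a)$ of $g_*\omega_F$.

The numbers $a_y$ are the degrees of the nonnegative summands of $g_*\omega_F$, so the claim is clear for $h=0$. Let $h=1$ and suppose that (B) fails. Then $a>a_1$ and $t:=w(a_1+1,0)>w(0,1)$. Every section of order greater than $a_1$ along $C$ lies in $H^0(L)$; this applies to $\phi_i$ for $i>a_1$. Since $\dim W_0(R_1^t)=1$, the space $R_1^t$ generates a subsheaf of rank one of $g_*\omega_F$. It contains $\phi_{a_1+1}$, so $R_1^t\subset H^0(L)$. As $\phi_i\in R_1^t$ for $i\le a_1$, the claim follows.

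\emph{Step 2.} Assuming that (B) fails, we prove (C). It is enough to consider rational $x\in[2,a-2]$. Write $(x,\hat w(x))=\sum\theta_i\,(i,w(i,0))$ as a convex combination with rational coefficients, and put
\[
D=\tfrac12\sum\theta_i\dv\phi_i .
\]
The coefficient of $C$ in $D$ is $x/2\ge1$. The horizontal part $D_h$ of $D$ has $D_hC=\gamma-1$. Put $\Theta_h=D_h/(\gamma-1)$.

If $Y$ has positive genus, put $\Theta=\Theta_h+C$. If $Y=\PP^1$, then by Step 1 the divisor $D-\frac x2C$ contains the pull-back of an effective $\QQ$-divisor on $Y\smallsetminus g(C)$ of degree $(a-x)/2\ge1$. So it contains $\sum b_Qg^*Q$ for some rational $b_Q\ge0$ with $\sum b_Q=1$. In this case put $\Theta=\Theta_h+C+\sum b_QC_Q$.

In both cases $0\le\Theta\le D$, the coefficients of $\Theta$ are at most $1$, and $K_F+\Theta-(K_g+\Theta_h)$ is numerically an effective vertical divisor. For $Y=\PP^1$ this divisor is $\sum_Q(1-b_Q)(g^*Q-C_Q)$.

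By Lemma \ref{lem!vertical}, the positive part of the Zariski decomposition of the big divisor $K_F+\Theta$ has degree $2\gamma-1$ on $C$. The nef curve $C$ is not in the negative part. By \cite[Theorem 6.4]{LM}, the fibre of $\Ok(K_F+\Theta)$ over $0$ is then a segment of length $2\gamma-1\ge3$. Apply Lemma \ref{lem!extension} with $c=\frac12$ and $t=\frac12\hat w(x)$. It shows that the fibre of $\K$ over
\[
\tfrac23\bigl(\tfrac x2-1,\tfrac12\hat w(x)\bigr)=\bigl(\tfrac{x-2}3,\tfrac{\hat w(x)}3\bigr)
\]
has length at least $2$. This is (C).
\end{proof}

\subsection{Proof of Theorem \ref{thm!slope}}
We may assume $\deg\E>0$. Then $G>0$ by Corollary \ref{cor!positive}. The inequality follows from Propositions \ref{prop!convex} and \ref{prop!admissible}, together with \eqref{eq!volumes} and \eqref{eq!degree}. It is optimal by Proposition \ref{prop!examples}. The statement about equality is contained in the next proposition, which we need again later.

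\begin{prop}\label{prop!gap}
Given $k\ge1$ and $N$, there is $0<\eta\le1$ with the following property. If $p_g(F)\ge4k+2$, $\vol(F)\le N$ and $\vol(K_{X/B})<(s_k+\eta)\deg\E$, then $F$ is $k$-extremal and $\E$ is ample.
\end{prop}

\begin{proof}
Suppose that there is a sequence of counterexamples with $\eta\to0$. Since $p\le N/2+2$, we may assume that $A$ is constant. Rescale the coordinate $t$ in each diagram so that $\mu_1=1$. The sets $P$ have bounded volume, and by admissibility they contain the three unit vectors. So they are uniformly bounded. By Blaschke's selection theorem we may assume that $P$ and $w$ converge.

Conditions (A), (B), (C) pass to the limit, and so does the inclusion $\Delta\times[0,\epsilon]\subset P$ of Corollary \ref{cor!positive}. The limit diagram has $I\le s_kS$, so it is an equality case of Proposition \ref{prop!convex}. Thus $A$ has two rows, with $(a_0,a_1)=(3k+1,k-1)$. In the limit $\area\Delta=2k$ and $w\ge\epsilon$.

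Far enough along the sequence, the integer $\vol(F)$ therefore equals $8k$, and $\mu_p>0$, so that $\E$ is ample. A surface with $K^2=2p_g-4$ is regular \cite{Ho}, so $Y=\PP^1$. The nonnegative part of $g_*\omega_F$ is then $\oo(3k+1)\oplus\oo(k-1)$. Hence $F$ is $k$-extremal, a contradiction.
\end{proof}

\section{Existence of a pencil}\label{sec!pencil}

The aim of this section is the following result.

\begin{teo}\label{thm!pencil}
For every $s<\frac{26}5$ there is $N$ such that every threefold $X$ of general type with $\vol(X)\le sp_g(X)$ and $p_g(X)\ge N$ has a pencil with $\vol(F)\le N$.
\end{teo}

\subsection{Small Seshadri constants}
For a nef $\QQ$-divisor $L$, let $\varepsilon(L)$ be its Seshadri constant at a very general point $x$. This is the infimum of $L\Gamma/\mult_x\Gamma$ over the curves $\Gamma$ through $x$.

We order monomials in local coordinates at $x$ first by degree and then lexicographically. The exponent of the first monomial of a section is a valuation. Up to a unimodular transformation, it is the valuation of a flag on the blowup of $x$. If $L$ is nef and big with $\varepsilon(L)\ge n$, then suitable large multiples $mL$ generate $(n-o(1))m$-jets at $x$ \cite[Theorem 6.4]{Dem}. So the Okounkov body of $L$ contains the simplex
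\begin{equation}\label{eq!simplex}
\bigl\{\xi\mid\xi_i\ge0,\ \textstyle\sum\xi_i\le n\bigr\}.
\end{equation}

In the opposite case there is a fibration. This principle and the method of proof are due to Nakamaye and to Hwang--Keum (see \cite{HK,Na}), and they rest on the differentiation argument of \cite{EKL}. We include the version that we need.

\begin{lem}\label{lem!seshadri}
Let $L$ be a nef $\QQ$-divisor on a smooth projective variety $V$ of dimension $2$ or $3$, and suppose $\varepsilon(L)<n$, where $n\ge1$. Then $V$ has a rational fibration, possibly to a point, whose general fibre $Z$ has positive dimension and $L^{\dim Z}Z\le(8n)^3$.
\end{lem}

\begin{proof}
For $x\in V$ let $B_t(x)$ be the common zero locus of all the sections of all the multiples $mL$ with multiplicity at least $tm$ at $x$. Take $x$ generic over a countable field of definition, and let $d(t)=\dim_xB_t(x)$. There is a curve $\Gamma$ through $x$ with $L\Gamma<n\mult_x\Gamma$, and it lies in $B_n(x)$. So $d(t)=d(2t)\ge1$ for some $t\in\{n,2n,4n\}$. Let $Z\ni x$ be a component of $B_t(x)$ of dimension $d(t)$. It is also a component of $B_{2t}(x)$.

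We claim that a section $\phi$ of $mL$ with $\mult_x\phi\ge2tm$ has multiplicity at least $tm$ along $Z$. Since $x$ is generic, $\phi$ moves in a family $\phi_z$ with $\mult_z\phi_z\ge2tm$. Also $Z$ spreads out to an irreducible $\mathcal Z\subset V\times V$ whose generic fibre over the first factor lies in $B_t(z)$. It contains the diagonal, so it dominates the second factor. The derivatives of $\phi_z$ in $z$ of order at most $tm$ have multiplicity at least $tm$ at $z$, so they vanish on $\mathcal Z$. The multiplicity of the function $(z,v)\mapsto\phi_z(v)$ along $\mathcal Z$ can be computed on a general slice $v=\text{constant}$. It is therefore at least $tm$, and the claim follows on setting $z=x$.

By the claim, $B_t(y)\subset B_{2t}(x)$ for $y\in Z$. A generic point $y$ of $Z$ is also generic in $V$. Hence $Z$ is the only component of $B_t(y)$ through $y$. So $x\mapsto Z$ is a rational map to the Chow variety, with general fibre $Z$.

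If $Z=V$, counting conditions at $x$ gives $L^{\dim V}\le t^{\dim V}$. If $Z$ is a curve, then it equals $\Gamma$ and is smooth at $x$, so $LZ<n$. In the remaining case $Z$ is a surface in a threefold. By the claim, $L-tZ$ is $\QQ$-effective and $\vol(L-tZ)\ge L^3-8t^3$. On the other hand $\vol(L-tZ)\le L^2(L-tZ)$, by Fujita approximation, since $L$ is nef. Thus $L^2Z\le8t^2$.
\end{proof}

\subsection{Threefolds fibred in curves}
By the \emph{rank} of a rational fibration on $X$ we mean the dimension of the restriction of $H^0(K_X)$ to its general fibre.

\begin{prop}\label{prop!curves}
Given $s<\frac{26}5$ and $\rho\ge1$, there is $r$ with the following property. If a threefold $X$ of general type with $\vol(X)\le sp_g(X)$ has a fibration in curves of rank $\rho$, then it has a pencil of rank at most $r$.
\end{prop}

We use the following consequence of the work of Berndtsson and P\u aun \cite{BP}. It is the special case of \cite[Theorem 2.11]{De} in which the twisting bundle is $m\Theta$ with its natural singular metric. The multiplier ideal occurring there is trivial because $\Theta C<1$, and sections on $C$ extend locally because $H^1$ vanishes.

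\begin{teo}\label{thm!BP}
Let $g\colon V\to Y$ be a fibration of smooth projective varieties. Let $C$ be the fibre over a regular value, and suppose that $C$ is a curve of genus at least two. Let $\Theta$ be an effective $\QQ$-divisor not containing $C$, with $\Theta C<1$. Then there is a divisor $A$ on $Y$ such that
\[
H^0\bigl(V,m(K_{V/Y}+\Theta)+g^*A\bigr)\to H^0\bigl(C,m(K_C+\Theta|_C)\bigr)
\]
is surjective for all sufficiently divisible $m$.
\end{teo}

\begin{proof}[Proof of Proposition \ref{prop!curves}]
We may assume that the fibration is a morphism $g\colon X\to Y$ to a smooth surface. Let $\mathcal V\subset g_*\omega_X$ be the subsheaf generated by global sections; it has rank $\rho$. After resolving the map from $Y$ to the Grassmannian, $\mathcal V$ is locally free and $H=\det\mathcal V$ is base point free. Fix an integer $n$, large in terms of $s$ and $\rho$.

Suppose that $\varepsilon(H)<n$. Then $Y$ has a pencil of curves $\Gamma$ with $H\Gamma\le(8n)^3$. Indeed, either Lemma \ref{lem!seshadri} gives one, or $H^2\le(8n)^3$. In the latter case we take the Stein factorization of a general pencil in $|H|$, or any pencil if $H$ is trivial. On the normalization of $\Gamma$, the globally generated bundle $\mathcal V$ has at most $H\Gamma+\rho$ sections. So the induced pencil on $X$ has rank at most $(8n)^3+\rho$.

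From now on we assume $\varepsilon(H)\ge n$, and we derive a contradiction. The constants implied by $O(\cdot)$ depend only on $\rho$.

\emph{Step 1: comparison of $K_Y$, $H$ and $K_X$.} The divisor $K_Y+\frac3nH$ is pseudoeffective. Otherwise its minimal model program ends with $\PP^2$ or a ruled surface. The lines or the rulings then give a covering family of curves on $Y$ with $\frac3nH\Gamma<-K_Y\Gamma\le3$, against $\varepsilon(H)\ge n$.

The map $g^*\omega_Y\to\Omega_X^2$ gives a map $\omega_{X/Y}^{-1}\to T_X$, whose image is tangent to the fibres. Take the Wronskian of a local frame of $\mathcal V$ with respect to this twisted vector field. It is a nonzero global section of $\rho K_X+eK_{X/Y}-g^*H$, where $e=\rho(\rho-1)/2$. For $n\ge6e$ the divisor $\frac12H+eK_Y$ is pseudoeffective, and hence so is $2(\rho+e)K_X-g^*H$. Put $c=2(\rho+e)+1$ and $\lambda=3c/n$. We conclude that
\begin{equation}\label{eq!big}
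cK_X-g^*H\quad\text{and}\quad\lambda K_X+g^*K_Y\quad\text{are big.}
\end{equation}

\emph{Step 2: counting canonical forms.} Let $y\in Y$ be very general, and let $C$ be the fibre over $y$, of genus $\gamma\ge2$. Expand a section $\phi$ of $mK_X$ along $C$, in local coordinates at $y$ ordered as above. This gives a first exponent $\xi(\phi)\in\NN^2$ and a leading coefficient in $H^0(C,mK_C)$. Adding the order of the leading coefficient at a point of $C$, we get an Okounkov body in $\RR^3$ of volume $\vol(X)/6$. Up to a unimodular transformation it is the body of a flag on the blowup of $C$.

Let $\Omega\subset\RR^2$ be its projection. Let $\Omega_\tau\subset\Omega$ be the convex set over which the fibres have length at least $\tau$, and put $r(\tau)=(\area\Omega_\tau)^{1/2}$. Then
\begin{equation}\label{eq!integral}
\vol(X)=6\int_0^\infty r(\tau)^2\,d\tau .
\end{equation}
The function $r$ is nonincreasing. By the Brunn--Minkowski inequality it is concave where $\Omega_\tau\ne\emptyset$. Put $r_0=r(0)$.

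The leading coefficients of the canonical forms with exponent $\xi$ span a space of dimension at most $\rho$, and the sum of these dimensions is $p_g(X)$. If the dimension exceeds $j$, then $\xi\in\Omega_{2j}$. This follows from Clifford's theorem and from Lemma \ref{lem!length}, whose proof applies here with the weights omitted.

By \eqref{eq!simplex} and \eqref{eq!big}, $\Omega$ contains a translate of $[0,\frac n{2c}]^2$. So a convex subset $\Omega'\subset\Omega$ has at most
\[
\area(\Omega'+[0,1]^2)\le\area\bigl(\Omega'+\tfrac{2c}n\Omega\bigr)\le\area\Omega'+O(1/n)\,r_0^2
\]
lattice points, by the monotonicity of mixed areas. Hence
\begin{equation}\label{eq!count}
p_g(X)\le\sum_{j=0}^{\rho-1}r(2j)^2+O(1/n)\,r_0^2 .
\end{equation}

\emph{Step 3: the truncated cone.} Put $\tau_0=6/(3+2\lambda)$ and $r_1=r(\tau_0)$. By \eqref{eq!big} we can fix an effective $D_0\sim_\QQ\lambda K_X+g^*K_Y$. We claim that
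\begin{equation}\label{eq!cone}
\frac{\Omega+2\xi(D_0)}{3+2\lambda}\subset\Omega_{\tau_0},\qquad\text{so that}\qquad r_1\ge\frac{r_0}{3+2\lambda}.
\end{equation}

Let $D\sim_\QQ K_X$ be effective, with horizontal part $D_h$. The points $\xi(D)$ are dense in $\Omega$. The divisor $D_h$ may contain $C$, so we first flatten it. By resolving the map to the relative Hilbert scheme, we find a composition $Y'\to Y$ of blowups over $y$ such that the strict transform $D_h'$ on $X'=X\times_YY'$ contains no fibre lying over $y$. Denote the projections by $\pi\colon X'\to X$ and $g'\colon X'\to Y'$. Since $g$ is smooth over $y$, the threefold $X'$ is smooth and $K_{X'/Y'}=\pi^*K_{X/Y}$.

The valuation $\xi$ has residue field the function field of $C$, and its centre on $X'$ is a fibre $C'\cong C$ of $g'$. Apply Theorem \ref{thm!BP} to $C'$ and $\Theta=\theta D_h'/(2\gamma-2)$, with $0<\theta<1$ rational. Choose $m_1$ and an effective $D_1\sim m_1\pi^*K_X-g'^*A$. Multiply the sections of $m(K_{X'/Y'}+\Theta)+g'^*A$ by an equation of the effective divisor
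\[
m\bigl(\pi^*(\tfrac12D+D_0)-\Theta\bigr)+D_1 .
\]
We obtain pluricanonical forms on $X$ of degree $m(\frac32+\lambda)+m_1$. Those coming from sections that do not vanish identically on $C'$ have exponent $m(\frac12\xi(D)+\xi(D_0))+\xi(D_1)$, because $\xi(\Theta)=0$. By the surjectivity in Theorem \ref{thm!BP}, their leading coefficients have moving part of degree $m(2\gamma-2+\theta)\ge m(2+\theta)$. Apply Lemma \ref{lem!length}, and let $m\to\infty$ and $\theta\to1$. This proves \eqref{eq!cone}.

\emph{Step 4: conclusion.} We have $\tau_0=2-O(1/n)$ and $\tau_0<2$. By \eqref{eq!integral}, the concavity of $r$ on $[0,\tau_0]$, and \eqref{eq!count},
\begin{align*}
\vol(X)&\ge4(r_0^2+r_0r_1+r_1^2)+12\sum_{j\ge2}r(2j)^2-O(1/n)\,r_0^2,\\
p_g(X)&\le r_0^2+r_1^2+\sum_{j\ge2}r(2j)^2+O(1/n)\,r_0^2 .
\end{align*}
Moreover
\[
4(r_0^2+r_0r_1+r_1^2)-\tfrac{26}5(r_0^2+r_1^2)=\tfrac25(3r_1-r_0)(3r_0-r_1),
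\]
and by \eqref{eq!cone} this is at least $-O(1/n)\,r_0^2$. Since $r_0^2\le\vol(X)$ for $n$ large, we get $\frac{26}5p_g(X)\le(1+O(1/n))\vol(X)$. For $n$ large this contradicts $\vol(X)\le sp_g(X)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm!pencil}}
We may assume that $X$ dominates a minimal model. Let $L$ be the pull-back of the canonical class of that model.

Suppose that $\varepsilon(L)\ge100$. By \eqref{eq!simplex}, the Okounkov body of $K_X$ at a very general point contains the cube $[0,\frac{100}3]^3$. So it has at most $(1.03)^3\vol(X)/6$ lattice points. It also has at least $p_g(X)$ of them, whence $\vol(X)>5.4\,p_g(X)$. This is excluded, so Lemma \ref{lem!seshadri} gives a fibration with $L^{\dim Z}Z\le800^3$.

The rank of this fibration is bounded by an absolute constant. Indeed $|73K_X|$ is birational \cite{CC}, and it maps $Z$ to a variety of bounded degree, whose linear span has bounded dimension. Multiplication by a power of a canonical form embeds the restriction of $H^0(K_X)$ to $Z$ in that of $H^0(73K_X)$.

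For $p_g(X)$ large this excludes $Z=X$. Applying Proposition \ref{prop!curves} if $Z$ is a curve, we find in every case a pencil $f\colon X\to B$ of rank at most $r$, where $r$ depends only on $s$.

The canonical forms are sections of a subbundle of $f_*\omega_X$ of rank at most $r$. So $K_X-mF$ is effective for some $m\ge p_g(X)/r-1$, and then $2K_X-K_{X/B}-(m-2)F$ is pseudoeffective. Assume $p_g(X)\ge6r$. Since $K_{X/B}$ is nef on a relatively minimal model,
\[
8\vol(X)\ge\vol\bigl(K_{X/B}+(m-2)F\bigr)\ge3(m-2)\vol(F)\ge\frac{3p_g(X)}{2r}\vol(F).
\]
Hence $\vol(F)\le28r$. \qed

\section{The sharp Noether inequalities}\label{sec!proof}

We now prove Theorem \ref{thm!main}. Part (3) is Proposition \ref{prop!examples}. For parts (1) and (2), assume that
\begin{equation}\label{eq!below}
\vol(X)\le s_kp_g(X)-e_k,\qquad e_k:=48k-s_k(4k+2)>0,
\end{equation}
and that $X$ has no pencil with $p_g(F)\le4k+1$ and $\vol(F)\le s_kp_g(F)$. We must show that, for $p_g(X)$ large, equality holds in \eqref{eq!below} and $X$ has a pencil of $k$-extremal surfaces over $\PP^1$.

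By Theorem \ref{thm!pencil} we may assume that there is a fibration $f\colon X\to B$ with $\vol(F)\le N$, where $N$ depends only on $k$. Let $b$ be the genus of $B$, $\E=f_*\omega_{X/B}$ and $p=p_g(F)$. Then $1\le p\le N/2+2$, and
\begin{equation}\label{eq!absolute}
\begin{aligned}
\vol(X)&\ge\vol(K_{X/B})+6(b-1)\vol(F),\\
p_g(X)&=\deg\E+p(b-1)+h^0(\E^\vee).
\end{aligned}
\end{equation}
The first line is computed on a relatively minimal model; for $b=0$ it is Siu's inequality for a difference of nef divisors \cite[Theorem 2.2.15]{La}. The second line is Riemann--Roch, and $h^0(\E^\vee)\le p$ because $\E$ is nef.

Suppose that $\vol(K_{X/B})\ge s\deg\E$ for some $s>0$ with $sp\le6\vol(F)$. Treating $b=0$ and $b\ge1$ separately, \eqref{eq!absolute} gives
\[
\vol(X)\ge sp_g(X)-6N .
\]
If $s>s_k$, this contradicts \eqref{eq!below} as soon as $p_g(X)>6N/(s-s_k)$.

We apply this twice. If $p\le4k+1$, then by \eqref{eq!easy} we may take $s=\vol(F)/p$. This exceeds $s_k$ by assumption and belongs to a finite set. So $p\ge4k+2$ once $p_g(X)$ is large.

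Next take $s=s_k+\eta$, with $\eta$ as in Proposition \ref{prop!gap}. The condition $sp\le6\vol(F)$ holds because $\vol(F)\ge2p-4$ and $p\ge6$. So for $p_g(X)$ large we must have $\vol(K_{X/B})<(s_k+\eta)\deg\E$. Hence $F$ is $k$-extremal and $\E$ is ample.

In particular $h^0(\E^\vee)=0$. Theorem \ref{thm!slope} and \eqref{eq!absolute} now give
\begin{align*}
\vol(X)&\ge s_k\bigl(p_g(X)-(4k+2)(b-1)\bigr)+48k(b-1)\\
&=s_kp_g(X)+(b-1)e_k .
\end{align*}
Comparing with \eqref{eq!below}, we find that $b=0$ and that equality holds. \qed

\end{document}
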